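\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\ft}{\mathfrak t}
\newcommand{\sD}{\mathsf D}
\newcommand{\se}{\mathsf e}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}

\begin{document}

\title{Degenerations of Negative K\"ahler-Einstein Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{K\"ahler-Einstein metrics, collapsing, Taub-NUT space}

\begin{abstract}
When a hypersurface with ample canonical bundle degenerates in a pencil to a union of transverse components, the total space is usually singular. For surfaces breaking into two pieces, Mandel built a K\"ahler-Einstein neck and proposed it as a model for the region that collapses. We determine the limiting geometry of the K\"ahler-Einstein metrics on the hypersurfaces themselves, at all points and scales, in every dimension and for any number of components. The curvature grows like a universal multiple of $(\log|t|)^2$, and the bubbles are modeled on the Taub-NUT space and its higher-dimensional analogues. The same method constructs Mandel's neck in all dimensions.
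\end{abstract}

\maketitle

\section{Introduction}

\subsection{K\"ahler-Einstein metrics}
A compact complex manifold with ample canonical bundle carries exactly one K\"ahler metric with $\Ric\omega=-\omega$ \cite{Aubin,Yau}. One can hope to describe this metric when the manifold is close to breaking into simpler pieces.

For normal crossing degenerations with smooth total space, and more generally for toroidal ones, Tian, Leung-Lu and Ruan \cite{Tian,LL,Ruan} proved convergence to the complete metrics of \cite{CY,Kob,TY} on the smooth part of the central fiber. Zhang \cite{Zhang} found collapsed limits in this setting, where the curvature stays bounded. For general degenerations Song \cite{Song} identified the noncollapsed limits. Much less is known where the metrics collapse with unbounded curvature. Fu, Hein and Jiang \cite{FHJ} treat surfaces acquiring an isolated elliptic singularity. Here we treat pencils with a reducible member.

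\subsection{Degenerations to a reducible hypersurface}
Let $M$ be a projective manifold of dimension $n+1\ge3$. Let $f_1,\dots,f_k$, $k\geq2$, be sections of line bundles $L_1,\dots,L_k$, let $f$ be a section of $L=\bigotimes L_i$, and put
\[ X_t=\{f_1\cdots f_k=tf\},\qquad Y_i=\{f_i=0\},\qquad D_I=\bigcap_{i\in I}Y_i,\qquad D_I^\circ=D_I\setminus\bigcup_{l\notin I}Y_l. \]
We assume that $K_M\otimes L$ is ample, that $X_0$ is a connected simple normal crossing divisor with components $Y_i$, and that $f|_{D_I}$ is transverse to zero when $|I|\ge2$. General polynomials on $\C P^{n+1}$ with $\deg f>n+2$ are an example. For small $t\ne0$ let $g_t$ be the K\"ahler-Einstein metric of $X_t$, with K\"ahler form $\omega_t$. Write
\[ T=\log|t|^{-2},\qquad H_m=\bigcup_{|I|=m+1}D_I\cap\{f=0\}\quad(m\ge1). \]
Each $H_m$ lies in every $X_t$. The total space is singular along $H_1\times\{0\}$, and the degeneration is not toroidal there.

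Mandel \cite{Man} studied the case $M=\C P^3$, $k=2$, following work of Sun and Zhang \cite{SZ} on Calabi-Yau hypersurfaces. The main theorem of \cite{Man} constructs circle-invariant K\"ahler-Einstein metrics on a surface with boundary, joining two Calabi model spaces over a curve. Their rescaled limits include the Taub-NUT space. That the metrics $g_t$ themselves look like this is put forward there as a hypothesis. We prove that they have the predicted limits, and we remove the restrictions on $n$ and $k$.

To locate a point of $X_t$, fix Hermitian metrics on the $L_i$ with $\|f_i\|,\|f\|<1$ and let $\ell_i=-\log\|f_i\|^2\in(0,\infty]$. On $X_t$ we have $\sum\ell_i>T$. So there is a unique level $h\in[T/k,T]$ such that the truncations
\[ \ell_i'=\min(\ell_i,h)\qquad\text{satisfy}\qquad\textstyle\sum\ell_i'=T. \]
Given $t_j\to0$ and $p_j\in X_{t_j}$, we write $p_j\to(q,a)$ if $p_j\to q$ in $M$ and $\ell'(p_j)/T_j\to a$. Every sequence subconverges in this sense. We then define $I$ by $q\in D_I^\circ$, and $J=\{i:a_i>0\}\subset I$.

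There are two kinds of model spaces. Let $g_I$ be the complete K\"ahler-Einstein metric on (the relevant component of) $D_I^\circ$. Let $F_J$ be the Cheng-Yau solution of $\det D^2F_J=e^{F_J}$ on the open simplex $\Delta_J=\{b\in\R_{>0}^J:\sum b_i=1\}$. Set
\[ S_{I,J}=D_I^\circ\times\Delta_J\times\R_{>0}^{I\setminus J},\qquad g_{I,J}=g_I+\tfrac12D^2F_J+\sum_{i\in I\setminus J}\frac{db_i^2}{b_i^2}. \]
If the largest coordinate of $a\in\Delta_J$ occurs at two indices $i\ne l$, put $\kappa_J(a)=\frac14(\partial_i-\partial_l)^2F_J(a)$. The second kind is a complete, nonflat, Ricci-flat K\"ahler metric $g_{TN_m}$ on $\C^{m+1}$, $m\ge1$, characterized in Section \ref{s:TN} by the growth of its potential. For $m=1$ it is the Taub-NUT metric.

\begin{theorem}\label{main}
Let $p_j\to(q,a)$. After passing to a subsequence, the pointed manifolds $(X_{t_j},\Lambda_j^2g_{t_j},p_j)$ behave as follows.
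\begin{enumerate}
\item If $\Lambda_j=1$, they converge to $(S_{I,J},g_{I,J})$ in the Gromov-Hausdorff sense.
\item If $\Lambda_j\to\infty$ and $\Lambda_j/T_j\to0$, they converge in the same sense to the product of a Euclidean space and a flat torus (possibly a point).
\item If $\Lambda_j=T_j$, they converge smoothly. Let $m\geq1$ be the largest integer for which $T_j\,d_{g_{t_j}}(p_j,H_m)$ is bounded. The universal cover of the limit is
\[ (\C^{m+1},\kappa_J(a)\,g_{TN_m})\times\C^{n-m-1}. \]
If there is no such $m$, the limit is flat.
\end{enumerate}
If $H_2=\emptyset$, for instance if $k=2$ or $n=2$, every nonflat limit in (3) is the product of $\C^{n-2}$ and the Taub-NUT space whose circles at infinity have length $4\pi^2$.
\end{theorem}

In Mandel's family the unrescaled limits are thus $Y_i\setminus D$ and $D\times\R$, where $D=Y_1\cap Y_2$. Exactly one Taub-NUT space bubbles off at each of the $\deg f_1\deg f_2\deg f$ points of $H_1$.

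\begin{theorem}\label{curv}
Suppose $H_1\ne\emptyset$. For small $t$,
\[ |\Rm(g_t)|\le C+C\big(T^{-1}+d_{g_t}(\cdot,H_1)\big)^{-2}. \]
As $t\to0$, $T^{-2}\max|\Rm(g_t)|$ tends to a positive constant that depends only on the largest $m$ with $H_m\neq\emptyset$. If $H_2=\emptyset$, then, with $|\Rm|^2=R_{abcd}R^{abcd}$,
\[ \max_{X_t}|\Rm(g_t)|\sim\frac{8\sqrt6}{\pi^2}(\log|t|)^2. \]
\end{theorem}

We also obtain the symmetric neck in all dimensions. The Calabi model metrics are recalled in Section \ref{s:neck}.

\begin{theorem}\label{neck}
Let $(D,\omega_D)$ be a compact K\"ahler manifold of dimension $n-1\geq1$ with $\Ric\omega_D=-\omega_D$. Let $L_1,L_2$ be Hermitian line bundles with curvatures $k_1\omega_D,k_2\omega_D$, and let $f\in H^0(L_1\otimes L_2)$ be transverse to zero. For fixed large $\ell_*$ and all small $t\neq0$, the manifold
\[ \mathcal M_t=\{(\zeta_1,\zeta_2)\in L_1\oplus L_2:\ \zeta_1\zeta_2=tf,\ \|\zeta_i\|^2\le e^{-\ell_*}\} \]
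carries a K\"ahler metric with $\Ric\omega=-\omega$ that is invariant under $(e^{i\theta}\zeta_1,e^{-i\theta}\zeta_2)$. Under the projection to $L_i$, these metrics converge smoothly on compact subsets of $\{0<\|\zeta_i\|^2<e^{-\ell_*}\}$ to the Calabi model metric. Theorem \ref{main} holds for them whenever $q\in D$.
\end{theorem}

When $D$ is a curve and the $L_i$ are multiples of $K_D$, removing a collar gives a neck as in \cite[Theorem 1.1]{Man}.

Unlike \cite{Man,SZ}, we do not glue, and we use no result of those papers. We compare the true potential with a model that is only continuous (Section \ref{s:model}) and show that closeness at one scale passes to all smaller scales (Section \ref{s:flat}). A uniqueness theorem identifies the limits (Section \ref{s:TN}). The maximum principle provides closeness at the largest scale (Section \ref{s:global}), and Section \ref{s:proofs} concludes. We do not obtain rates of convergence.

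Metrics of Taub-NUT type on $\C^{m+1}$ were first constructed, by other means, by Li \cite{Li1} for $m=2$ and Ma \cite{Ma} for $m\ge3$. We expect $g_{TN_m}$ to belong to their families but do not prove this. The use of Savin's theorem on covers of collapsing regions follows Li \cite{Li2}. Combining a nonconcentration estimate with a decay iteration is in the spirit of Chiu and Sz\'ekelyhidi \cite{CS}.

\section{The Local Model}\label{s:model}

\subsection{Weak solutions}
For a continuous plurisubharmonic (psh) function we understand $\MA(u)=\det(u_{a\bar b})$ in the sense of Bedford and Taylor \cite{BT}. This measure is continuous under locally uniform convergence and does not charge analytic hypersurfaces. The comparison principle says that if $\MA(u)\ge\MA(v)$ on a bounded domain, then $u-v$ attains its maximum on the boundary. For a constant $K$, the inequality $\MA(u)\ge K$ is preserved by maxima, by convex combinations, and by adding continuous psh functions. For continuous densities, these weak solutions are viscosity solutions \cite{EGZ,Wang}.

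\begin{lemma}\label{savin}
Let $u_j$ be continuous psh functions on a domain with $\MA(u_j)=e^{\lambda_ju_j+P_j}$, where $0\le\lambda_j\le1$ and the $P_j$ are pluriharmonic and locally uniformly bounded. Suppose $u_j\to u$ locally uniformly, with $u$ smooth and strictly psh. Then on each compact set $u_j$ is eventually smooth, and $u_j\to u$ smoothly.
\end{lemma}
\begin{proof}
Along a subsequence $\lambda_j$ and $P_j$ converge smoothly, and $u$ solves the limit equation. On a ball, the implicit function theorem for the Dirichlet problem gives smooth solutions $u_j'\to u$ of the $j$-th equation. Savin's theorem \cite[Theorem 1.1]{Savin} concerns a degenerate elliptic equation that is solved by $0$ and is smooth and uniformly elliptic near $0$. It says that viscosity solutions that are small in $C^0$ are small in $C^{2,\alpha}$ in the interior. Apply it to $u_j-u_j'$ and use Schauder estimates.
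\end{proof}

\subsection{Flat metrics with torus symmetry}
Fix an integer $0\le m\le n-1$, the \emph{rank}. Write points of $\C^n$ as $(z_0,\dots,z_m,w)$ and put
\[ y=z_0\cdots z_m,\quad\xi_i=\log|z_i|^2,\quad s=\textstyle\sum\xi_i,\quad\rho=\max\{\xi_0,\dots,\xi_m,|y|,|w|\}, \]
\[ B_r=\{\rho<r\},\qquad B_r^\sigma=B_r\cap\{|y|\ge\sigma r\}. \]
Let $\ft=\{x\in\R^{m+1}:\sum x_i=0\}$ and $E=\ft\times\C\times\C^{n-m-1}$. For $h\in\ft$ let $\tau_h(z,w)=((e^{h_i/2}z_i),w)$. This map translates $\xi$ by $h$ and preserves $y$ and the volume form.

For $\alpha$ in the closed standard simplex define $\pi_\alpha=(\xi-s\alpha,y,w):\{y\ne0\}\to E$, and let $\pi=\pi_{(1,0,\dots,0)}$. We call $(\log z_1,\dots,\log z_m,y,w)$ the \emph{flat coordinates}. A function $U$ on $E$ gives a function $U\circ\pi$ of them. We call $U$ strictly psh if this function is, and we write $\sD(U)$ for its Monge-Amp\`ere determinant. The coordinates $((\log z_i-\alpha_i\log y)_{i\ge1},y,w)$ have Jacobian $\pm1$ with respect to $(z,w)$. Hence $\MA(U\circ\pi_\alpha)=\sD(U)\circ\pi_\alpha$ for every $\alpha$.

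Let $Q$ be a positive definite real quadratic form on $E$. Constants will be uniform for $Q$ in compact sets. Each $Q\circ\pi_\alpha$ is the potential of a flat metric, and we now replace these by a function that extends across $\{y=0\}$. Write a linear function on $E$ as $A=\sum\nu_ix_i+A'(y,w)$ with $\min\nu_i=0$. Then $\hat A=\sum\nu_i\xi_i+A'(y,w)$ is psh on $\C^n$. Define
\[ N_Q=\max\{\hat A:A\le\sqrt Q\},\qquad\hat Q=N_Q^2. \]

\begin{lemma}\label{hat}
The functions $N_Q$ and $\hat Q$ are continuous and psh. Moreover:
\begin{enumerate}
\item $C^{-1}\rho\le N_Q\le C\rho$, $N_Q$ is Lipschitz in $(\xi,y,w)$, and $|\hat Q-\hat Q'|\le C\|Q-Q'\|\rho^2$;
\item $\hat Q=\max_\alpha Q\circ\pi_\alpha$ if $s\ge0$, and $\hat Q=\min_\alpha Q\circ\pi_\alpha$ if $-\infty<s\le0$;
\item $|\hat Q-Q\circ\pi_\alpha|\le Cr\log r$ on $B_r\cap\{|y|\ge1\}$ for $r\ge2$.
\end{enumerate}
\end{lemma}
\begin{proof}
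Each $\hat A$ is continuous into $[-\infty,\infty)$, and $\hat A$ is jointly upper semicontinuous as $A$ ranges over a compact set. So $N_Q$ is continuous, hence psh. The upper bound holds because $\nu_i\ge0$. For the lower bound take $\nu=0$ or, if $m\geq1$, a small multiple of a basis vector; if $m=0$ note that $\xi_0\le|y|$. The last claim in (1) holds since $Q\mapsto\hat Q$ is monotone and homogeneous. Finally $A\circ\pi_\alpha=\hat A-s\langle\nu,\alpha\rangle$ and $\min_\alpha\langle\nu,\alpha\rangle=0$. This gives (2), by the minimax theorem when $s\le0$, and (3) follows.
\end{proof}

\subsection{Barriers}
Computing in the coordinates $\log z_i$, we find for $c\geq0$ that on $\{y\neq0\}$
\begin{equation}\label{MAchi}
\MA\Big(r^2\sum|z_i|^{2/r}+c|y|^2+|w|^2\Big)=|y|^{2/r}\Big(|y|^{-2}+c\sum|z_i|^{-2/r}\Big).
\end{equation}
Treating $|y|\ge1/r$ and $|y|\le1/r$ separately, we have for $r\ge2$
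\begin{equation}\label{elem}
|y|^{2/r}(1+r^{-2}|y|^{-2})\ge r^{-2/r}\ge\tfrac13.
\end{equation}
So for $1/r\le\sigma\le1$ the psh function $\chi=\sigma^{2/n}(r^2\sum|z_i|^{2/r}+\sigma^{-2}|y|^2+|w|^2)$ satisfies
\begin{equation}\label{chi}
\MA(\chi)\ge\tfrac19,\qquad0\le\chi\le C\sigma^{2/n}r^2\qquad\text{on }B_r\setminus B_r^\sigma.
\end{equation}

\begin{lemma}\label{subsuper}
For $r\ge2$ there are continuous psh functions $Q^\pm$ on $\overline B_r$ with $\MA(Q^-)\ge\sD(Q)\ge\MA(Q^+)$ and $|Q^\pm-\hat Q|\le Cr\log r$.
\end{lemma}
\begin{proof}
Let $\hat Q_c$ be obtained by replacing every $\xi_i$ by $\xi_i+c$ in the definition of $\hat Q$, keeping $y$. As in Lemma \ref{hat}(2), it is a maximum of flat potentials with determinant $\sD(Q)$ where $s+(m+1)c\ge0$, and a minimum of them elsewhere on $\{y\neq0\}$.

Take $Q^+=\hat Q_c$ with $c=-2\log r$. Off $\{y=0\}$ it is locally semiconvex by its definition and locally semiconcave as a minimum, so it is $C^{1,1}$. At each point it is touched from above by one of the flat potentials. Thus $\MA(Q^+)\le\sD(Q)$.

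By Equation \ref{MAchi}, the function $\chi'=r\sum|z_i|^{2/r}+r^{-1}|w|^2\le Cr$ has $\MA(\chi')\ge r^{-n}|y|^{-1}\ge\sD(Q)$ where $|y|<\epsilon=\min(1,r^{-n}/\sD(Q))$. Take $Q^-=\hat Q_c+\chi'$ with $(m+1)c=1-2\log\epsilon$.
\end{proof}

The next lemma says that the difference of two solutions cannot concentrate near $\{y=0\}$. It needs no regularity.

\begin{lemma}\label{thin}
There are $c_0,\eta_0\in(0,1)$ and $C$ with the following property. Let $r\ge2$, $1/r\le\sigma<1$ and $\eta\le\eta_0$. Let $u,v$ be continuous psh functions on $\overline B_r$ within $\eta r^2$ of $\hat Q$, with $\MA(u)\ge\sD(Q)\ge\MA(v)$. Then
\[ \sup_{B_{c_0r}}(u-v)\le\sup_{B_r^\sigma}(u-v)_++C(\eta+\sigma^{2/n})\sup_{B_r}(u-v)_+. \]
\end{lemma}
\begin{proof}
Choose $c_1,c_0$ so that $N_Q\ge2c_1r$ on $\partial B_r$ and $N_Q\le c_1r$ on $B_{c_0r}$. The function $V=N_Q^2-(N_Q-c_1r)_+^2$ is convex and nondecreasing in $N_Q$, hence psh. Let $\mathsf M=\sup_{B_r}(u-v)_+$ and $\epsilon=\mathsf M/(c_1r)^2\le1$. By Equation \ref{chi},
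\[ u'=(1-\epsilon)u+\epsilon(V+C\chi) \]
has $\MA(u')\ge\sD(Q)$ on $B_r\setminus B_r^\sigma$. On the closure of this domain,
\[ u'=u-\epsilon(N_Q-c_1r)_+^2+O\big((\eta+\sigma^{2/n})\mathsf M\big). \]
The term $\epsilon(N_Q-c_1r)_+^2$ is at least $\mathsf M$ on $\partial B_r$ and vanishes on $B_{c_0r}$. Now compare $u'$ with $v$ on $B_r\setminus B_r^\sigma$.
\end{proof}

\section{Improvement of Flatness}\label{s:flat}

\subsection{From one scale to the next}
\begin{definition}
A continuous psh function $\phi$ on $\overline B_r$ is \emph{$(\eta,Q)$-flat} if $\MA(\phi)=\sD(Q)e^{\lambda\phi+P}$ with $\lambda\ge0$ constant and $P$ pluriharmonic, and
\[ |\phi-\hat Q|\le\eta r^2,\qquad|P|+\lambda r^2\le\eta^2. \]
\end{definition}

Let $\Delta_Q$ be the linearization of $\log\sD$ at $Q$. It is an elliptic operator on $E$ with constant coefficients.

\begin{lemma}\label{good}
Let $\phi_j$ be $(\eta_j,Q_j)$-flat on $B_{r_j}$, where $\eta_j\to0$, $r_j\to\infty$ and $Q_j\to Q$.
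\begin{enumerate}
\item For each $\sigma>0$, $r_j^{-2}(\phi_j-Q\circ\pi)\to0$ uniformly on $B^\sigma_{r_j/2}$, together with all derivatives in the flat coordinates divided by $r_j$.
\item Let $\phi_j^*$ be a second such sequence, or $Q_j\circ\pi$. Suppose that on $B_{r_j}\cap\{|y|\ge1\}$ we have $|\phi_j-\phi_j^*|\le2\epsilon_jr_j^2$ and $\log(\MA(\phi_j)/\MA(\phi_j^*))=o(\epsilon_j)$. Then along a subsequence
\[ \frac{\phi_j-\phi_j^*}{\epsilon_jr_j^2}=v(\pi/r_j)+o(1)\quad\text{on }B_{r_j/4}^\sigma\text{ for every }\sigma>0, \]
where $|v|\le2$ and $\Delta_Qv=0$ on a fixed neighborhood of $0\in E$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from Lemmas \ref{hat}(3) and \ref{savin}. By (1), the quotient in (2) solves a linear elliptic equation with right side $o(1)$ and coefficients converging smoothly to constants. So it subconverges off $\{y=0\}$. It has period $2\pi/r_j$ in each $\arg z_i/r_j$, so the limit is a function on $E$. A bounded harmonic function extends across the codimension two subspace $\{y=0\}$.
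\end{proof}

\begin{proposition}\label{decay}
There are $\theta\in(0,\frac14)$, $\eta_1>0$ and $C$ with the following property. If $\phi$ is $(\eta,Q)$-flat on $B_r$ and $r^{-1/2}\le\eta\le\eta_1$, then $\phi\circ\tau_h-A$ is $(\eta/2,Q')$-flat on $B_{\theta r}$ for some $Q'$, $h\in\ft$ and affine function $A(y,w)$ with
\[ \|Q'-Q\|\le C\eta,\qquad|h|\le C\eta r,\qquad\sup_{B_r}|A|\le C\eta r^2. \]
\end{proposition}
\begin{proof}
It suffices to prove this along a subsequence of any sequence with $\eta\to0$ and $Q$ convergent, with $\theta$ and $C$ independent of the sequence. We suppress the index. Since $r\log r=o(\eta r^2)$, Lemma \ref{good}(2) applies with $\phi^*=Q\circ\pi$ and $\epsilon=\eta$. Expand $v=v_0+v_1+v_2+O(|\cdot|^3)$ into homogeneous terms. All coefficients are bounded by interior estimates.

Let $Q'$ be the multiple of $Q+\eta v_2$ with $\sD(Q')=\sD(Q)e^{P(0)}$. Because $v_2$ is harmonic, $Q'=Q+\eta v_2+o(\eta)$. Completing the square in $x$ gives $h$ and $A$, with the stated bounds, such that
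\[ (Q'+\eta rv_1+\eta r^2v_0)(x+h,y,w)=Q'(x,y,w)+A(y,w). \]
Put $\phi'=\phi\circ\tau_h-A$ and $r'=\theta r/c_0$. Then $|\phi'-\hat Q'|$ is at most $C\eta r^2$ on $B_{r'}$, and at most $(C\theta^3+o(1))\eta r^2$ on $B_{r'}^\sigma$. Apply Lemma \ref{thin} on $B_{r'}$ to the pairs $(e^{C\eta^2}\phi',Q'^+)$ and $(Q'^-,e^{-C\eta^2}\phi')$. It gives
\[ |\phi'-\hat Q'|\le(C\theta^3+C\sigma^{2/n}+o(1))\eta r^2\quad\text{on }B_{\theta r}. \]
This is at most $\frac12\eta(\theta r)^2$ if $\theta$ and then $\sigma$ are small.

The new pluriharmonic term is $P'=P\circ\tau_h-P(0)+\lambda A$. For $p\in B_{2\theta r}$ and $r$ large, the disc $\{\zeta p:|\zeta|\le(4\theta)^{-1/n}\}$ lies in $B_r$, so $|P(p)-P(0)|\le C\theta^{1/n}\eta^2$. Hence $|P'|+\lambda(\theta r)^2\le\eta^2/4$ for small $\theta$.
\end{proof}

\subsection{Estimates at all scales}
Call $Q$ \emph{standard} if $Q=\kappa|x|^2+Q_1(y,w)$ with $Q_1$ Hermitian. A \emph{flat sequence} consists of a standard $Q$, functions $\phi_j$ that are $(\eta_j,Q)$-flat on $B_{R_j}$, and points $p_j$, where
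\[ \eta_j\to0,\qquad R_j\to\infty,\qquad w(p_j)=0,\qquad\rho(p_j)=o(R_j). \]
It is \emph{centered} if also
\begin{equation}\label{centered}
|\phi_j-\hat Q|\le C(1+\rho)^{3/2}+o(1)\rho^2\quad\text{on }B_{R_j}.
\end{equation}
Lemma \ref{good} then applies at all radii $r_j\le R_j$ that tend to infinity.

\begin{proposition}\label{center}
A flat sequence becomes centered after composing with translations $\tau_{h_j}$, $|h_j|=o(R_j)$, subtracting affine functions of $(y,w)$, and halving $R_j$.
\end{proposition}
\begin{proof}
Fix a large $j$. Put $r_l=\theta^lR_j$ and $\epsilon_l=\max(2^{-l}\eta_j,r_l^{-1/2})$, so that $\sum_{i\le l}\epsilon_i\le C(\eta_j+r_l^{-1/2})$. We can therefore iterate Proposition \ref{decay}, with the forms staying near $Q$, until $r_l$ drops below a large constant. We get $(\epsilon_l,Q^{(l)})$-flat functions on $B_{r_l}$ with $\|Q^{(l)}-Q\|\le C(\eta_j+r_l^{-1/2})$.

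The numbers $\epsilon_lr_l$ decrease geometrically. So the translations made after step $l$ add up to $O(\epsilon_lr_l)$, and the affine functions add up to $O(\epsilon_lr_l^2)$ on $B_{r_l}$. By Lemma \ref{hat}(1), the last function is within $C(\eta_j+r_l^{-1/2})r_l^2$ of $\hat Q$ on $B_{r_l/2}$ for every $l$.
\end{proof}

\subsection{Changing the rank}\label{s:rank}
Define $\Pi(\xi)\in\ft$ by $\Pi_i=\xi_i-s/(m+1)$ if $s\ge0$, and by $\Pi_i=\max(\xi_i,c)$ for a suitable level $c$ if $s\le0$. In the second case $\Pi$ minimizes $|x|$ among the $x\in\ft$ with all $x_i\geq\xi_i$. Put $\varpi=(\Pi(\xi),y,w):\C^n\to E$. Then $|\varpi|$ is comparable to $\rho$, and for standard $Q$ we have $\hat Q=Q\circ\varpi+O(r\log r)$ on $B_r$.

Suppose that $r_j\to\infty$, $w(p_j)=0$ and $\varpi(p_j)/r_j\to\se^*=(x^*,0,0)$. Let $\Sigma$ be the set of indices where $x_i^*$ is smallest. Then $\xi_l(p_j)/r_j\to x_l^*$ for $l\notin\Sigma$. We introduce coordinates $(z_i')_{i\in\Sigma}$ and $w'=(w'',w)$ of rank $|\Sigma|-1$ through the map
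\[ G_j:\qquad z_l=z_l(p_j)e^{w_l''}\ \ (l\notin\Sigma),\qquad z_i=z_i'\prod_{l\notin\Sigma}z_l^{-1/|\Sigma|}\ \ (i\in\Sigma). \]
It preserves $y$ and has Jacobian $\pm1$. Also $p_j=G_j(p_j')$ with $w'(p_j')=0$ and $\rho'(p_j')=o(r_j)$. For small fixed $\delta$, the $\xi_l$ with $l\notin\Sigma$ stay above the level $c$ on $B'_{\delta r_j}$. So there
\begin{equation}\label{L}
\varpi\circ G_j/r_j=\se^*+\mathsf L(\varpi'/r_j)+o(1),
\end{equation}
where the linear map $\mathsf L$ fixes $y,w$ and sets $x_l=2\operatorname{Re}w_l''$ and $x_i=x_i'-|\Sigma|^{-1}\sum_{l\notin\Sigma}x_l$.

Let $U$ be smooth and strictly psh near $\se^*$, and symmetric in the $x_i$, $i\in\Sigma$. Permutations preserve no nonzero linear form in $x'$, and no quadratic form other than multiples of $|x'|^2$. Hence
\begin{equation}\label{taylor}
U(\se^*+\mathsf L\se)=A(y,w')+Q'(\se)+O(|\se|^3),
\end{equation}
with $A$ a pluriharmonic polynomial, $Q'$ standard and $\sD(Q')=\sD(U)(\se^*)$. If $i\ne l$ lie in $\Sigma$, then $Q'$ has $\kappa=\frac14(\partial_i-\partial_l)^2U(\se^*)$. Equations \ref{L} and \ref{taylor} give the following.

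\begin{lemma}\label{rank}
Suppose $\MA(\phi_j)=e^{\lambda_j\phi_j+P_j}$ with $0\le\lambda_j\le r_j^{-2}$ and $P_j$ pluriharmonic. Suppose that $r_j^{-2}\phi_j-U(\varpi/r_j)$ and $\MA(\phi_j)-\sD(U)(\varpi/r_j)$ tend to zero uniformly where $\varpi/r_j$ is near $\se^*$. If $\delta_j\to0$ slowly enough, then
\[ \phi_j'=\phi_j\circ G_j-r_j^2A(\cdot/r_j),\qquad R_j'=\delta_jr_j,\qquad p_j' \]
form a flat sequence of rank $|\Sigma|-1$.\qed
\end{lemma}

\section{Construction of the Taub-NUT Spaces}\label{s:TN}

\subsection{Entire solutions}
An \emph{entire solution of type $Q$} is a continuous psh function $\Phi$ on $\C^n$ with $\MA(\Phi)=\sD(Q)$ and $|\Phi-\hat Q|\le C(1+\rho)^{3/2}$.

\begin{proposition}\label{unique}
If $\Phi$ and $\Phi'$ are entire solutions of type $Q$, then $\Phi'=\Phi\circ\tau_h+A$ for some $h\in\ft$ and some affine function $A(y,w)$.
\end{proposition}
\begin{proof}
We first show that for large $r$
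\begin{equation}\label{lip}
\sup_{B_r}|\Phi\circ\tau_h-\Phi|\le C|h|r\qquad(|h|\le r).
\end{equation}
It suffices to treat $|h|\le1$. Call the left side $\mathsf M(r)$. For a small fixed $\sigma$, Lemma \ref{good}(1) gives the bound on $B_r^\sigma$, and Lemma \ref{thin} then gives $\mathsf M(c_0r)\le C|h|r+c_0^3\mathsf M(r)$. Iterate this outward, using $\mathsf M(r)=O(r^{3/2})$.

Now let $\mathcal E(r)$ be the minimum of $\sup_{B_r}|\Phi'-\Phi\circ\tau_h-A|$ over $|h|\le r$ and $A$. Then $\mathcal E(r)\le Cr^{3/2}$. By Lemma \ref{hat}(3), looking at the dependence on $x$, a minimizer $(h_r,A_r)$ has $|h_r|\le Cr^{1/2}$. We claim that for some small $\vartheta$ and all large $r$,
\begin{equation}\label{Edecay}
\mathcal E(\vartheta r)\le\vartheta^{7/4}\mathcal E(r).
\end{equation}
This is clear if $\mathcal E(r)=0$. Otherwise take any sequence $r\to\infty$ and apply Lemma \ref{good}(2) to $\Phi'$ and $\Phi_r=\Phi\circ\tau_{h_r}+A_r$, with $\epsilon=\mathcal E(r)/r^2$. Write the affine part of $v$ at $0$ as $\partial_{h'}Q+A'(y,w)$ with $h'\in\ft$, and put
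\[ \tilde\Phi_r=\Phi_r\circ\tau_{\epsilon rh'}+\mathcal E(r)A'(\cdot/r). \]
By Lemma \ref{good}(1), $|\Phi'-\tilde\Phi_r|\le(C\vartheta^2+o(1))\mathcal E(r)$ on $B^\sigma_{\vartheta r/c_0}$. By Equation \ref{lip}, it is at most $C\mathcal E(r)$ on $B_r$. Lemma \ref{thin} yields $\mathcal E(\vartheta r)\le(C\vartheta^2+C\sigma^{2/n}+o(1))\mathcal E(r)$, which proves the claim.

By Equation \ref{Edecay}, $\mathcal E(r)\le C\vartheta^{l/4}r^{3/2}$ for all $l$, so $\mathcal E(r)=0$ for large $r$. By Lemma \ref{good}(1), $\Phi$ is strictly convex in $x$ on $B_r^\sigma$. Hence $(h_r,A_r)=(h_{r'},A_{r'})$ for $r\le r'\le2r$, and the minimizer is independent of $r$.
\end{proof}

If $Q$ is standard, we can rescale $z_0$, replace $w$ by a linear function of $(y,w)$, and divide by $\kappa$. This turns an entire solution of type $Q$ into one of type $Q_0=|x|^2+|y|^2+|w|^2$.

\begin{lemma}\label{product}
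Up to an affine function of $w$, an entire solution of type $Q_0$ equals $\Phi_m(z)+|w|^2$, where $\Phi_m$ is an entire solution of type $|x|^2+|y|^2$ on $\C^{m+1}$.
\end{lemma}
\begin{proof}
For each vector $c$, the function $\Phi^c=\Phi(z,w+c)-2\operatorname{Re}\langle w,c\rangle-|c|^2$ is again an entire solution, so it equals $\Phi\circ\tau_h+A$. By Lemma \ref{good}(1), on $B_r^\sigma$ we have both $\Phi^c-\Phi=o(r)$ and $\Phi\circ\tau_h-\Phi=\partial_hQ_0\circ\pi+o(r)$. Thus $h=0$ and $A$ is constant. This constant is additive and continuous in $c$, hence linear.
\end{proof}

We define $g_{TN_m}$ to be the metric with K\"ahler form $\ddb\Phi_m$, so that $g_{TN_0}$ is flat. By Proposition \ref{unique} it is unique up to isometry. We prove next that it is smooth. Its existence will come from the proof of Theorem \ref{main}.

\subsection{Local rescaled geometries}\label{s:descent}
Take a flat sequence, center it, and put $r_j=\rho(p_j)$. Along a subsequence, one of four cases occurs.

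\smallskip\noindent\textbf{Case 1.} $m=0$. Here $\hat Q=Q$, and $R_j^{-2}\phi_j(R_j\,\cdot)\to Q$ smoothly near $0$ by Lemma \ref{savin}.

\smallskip\noindent\textbf{Case 2.} $m\ge1$, $r_j\to\infty$ and $|y(p_j)|\ge\sigma r_j$ for some $\sigma>0$. Lemma \ref{good}(1) applies around $p_j$ at scale $r_j$.

\smallskip\noindent\textbf{Case 3.} $m\ge1$ and $r_j$ is bounded.

\smallskip\noindent\textbf{Case 4.} $m\ge1$, $r_j\to\infty$ and $y(p_j)=o(r_j)$. Then $\varpi(p_j)/r_j$ subconverges to $(x^*,0,0)$ with $x^*\ne0$. Lemma \ref{rank} with $U=Q$ gives a flat sequence of smaller rank and the same $\kappa$. We center it and begin again.

\smallskip
We call this procedure the \emph{descent}. It ends in Case 1, 2 or 3.

\begin{proposition}\label{limit}
\begin{enumerate}
\item Every $\Phi_m$ is smooth. The metric $g_{TN_m}$ is complete, has bounded curvature, and is not flat if $m\ge1$.
\item In a centered flat sequence, the $\phi_j$ subconverge smoothly on compact sets to an entire solution.
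\item For any flat sequence, in the last coordinates of the descent, the metrics subconverge smoothly on bounded sets around $p_j$. The limit is flat $\C^n$ in Cases 1 and 2. In Case 3 it is $(\C^{m'+1},\kappa g_{TN_{m'}})\times\C^{n-m'-1}$, where $m'$ is the last rank.
\end{enumerate}
\end{proposition}
In Case 2 the last coordinates are understood to be the flat ones.
\begin{proof}
We use induction on the rank. Rank $0$ follows from Proposition \ref{unique} and Case 1.

(1) With any points $p_j\to\infty$ in $\C^{m+1}$, the function $\Phi_m$ forms a centered flat sequence in Case 2 or 4. By induction, along a subsequence $\Phi_m$ is smooth near $p_j$, its curvature at $p_j$ is bounded, and unit speed geodesics from $p_j$ exist for a definite time. In particular $\Phi_m$ is smooth outside a compact set. On a ball, the Dirichlet problem with smooth data and smooth positive density has a smooth solution \cite{CKNS}. On a large ball it equals $\Phi_m$ by comparison. So $\Phi_m$ is smooth, and completeness and the curvature bound follow. By Lemma \ref{good}(1) there are balls of radius $r\to\infty$ and volume $O(r^{m+2})$. So the metric is not Euclidean, and, being complete and simply connected, it is not flat.

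(2) Fix a small $\sigma$. By Lemma \ref{good}(1) and a contradiction argument, for each large $r$ the $\phi_j$ are eventually bounded in $C^1(B_r^\sigma)$. Pass to a subsequence converging uniformly on all these sets, and let $\mathsf M(r)=\limsup_{i,j\to\infty}\sup_{B_r}|\phi_i-\phi_j|$. After multiplying the $\phi_j$ by factors tending to $1$, Lemma \ref{thin} gives $\mathsf M(c_0r)\le c_0^3\mathsf M(r)$ for large $r$. Since $\mathsf M(r)\le Cr^{3/2}$ by Equation \ref{centered}, $\mathsf M=0$. So the $\phi_j$ converge locally uniformly to an entire solution. It is smooth by (1) and Lemma \ref{product}, and Lemma \ref{savin} applies.

(3) This follows from (2), Lemma \ref{product} and the description of the cases.
\end{proof}

Let $c_m=\sup|\Rm(g_{TN_m})|$ for $m\geq1$. For $\Phi_{m+1}$ and $p_j=(0,\dots,0,j)$ the descent ends in rank $m$, so $c_m\le c_{m+1}$.

We also need a bound on distances. Let $o_r$ be the point $z=(r,1,\dots,1)$, $w=0$.

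\begin{lemma}\label{dist}
In a centered flat sequence of smooth functions, along a subsequence,
\[ d(0,o_r)\le Cr\quad(1\le r\le R_j/4),\qquad d(0,p_j)\le C(1+\rho(p_j)). \]
\end{lemma}
\begin{proof}
The path $r\mapsto o_r$ has bounded speed for large $r$ by Lemma \ref{good}(1), and Proposition \ref{limit}(2) controls compact sets. This gives the first bound, and the second in Cases 1--3. In Case 4, by induction on the rank, $p_j$ is within $O(\delta_jr_j)$ of a point with $|y|=\delta_jr_j/8$ and $\rho\le Cr_j$. If $\delta_j\to0$ slowly, the metric is uniformly close to the flat one on $\{\rho\le2Cr_j,\ |y|\ge\delta_jr_j/8\}$. So that point is within $O(r_j)$ of $o_{r_j}$.
\end{proof}

\subsection{The Taub-NUT space}\label{s:lebrun}
LeBrun \cite{LeB} wrote the Taub-NUT metric on $\C^2$ with the potential
\[ \Phi=2(\mu_0+\mu_1)+\tfrac12(\mu_0^2+\mu_1^2),\qquad|z_0|^2=\mu_0e^{(\mu_0-\mu_1)/2},\quad|z_1|^2=\mu_1e^{(\mu_1-\mu_0)/2}. \]
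It has $\MA(\Phi)=4=\sD(Q_0)$ and $|y|^2=\mu_0\mu_1$. At infinity $\rho$ is comparable to $\mu_0+\mu_1$, and $\Pi_0=\frac12(\mu_0-\mu_1)+O(\log\rho)$. Hence $\Phi=\hat Q_0+O(\rho\log\rho)$, and $g_{TN_1}$ is the Taub-NUT metric. Its circles at infinity have length $2\pi\sqrt8$.

If these circles have length $2\pi l$, the Gibbons-Hawking function is $1+l/(2r)$, and the classical formula for the curvature reads $|\Rm|^2=6l^2(r+l/2)^{-6}$. So $\max|\Rm|=8\sqrt6/l^2$.

\section{Limiting Behavior of the K\"ahler-Einstein Potential}\label{s:global}

\subsection{The model potentials}
Choose a metric on $K_M$ so that $K_M\otimes L$ has curvature $\omega_M>0$. After scaling the metrics on the $L_i$, we may assume that $\ell_i\ge\ell_*\geq1$ and that $\pm\ddb\ell_i\le\frac{\ell_*}{4k}\omega_M$ off $Y_i$.

Near $q\in D_I^\circ$ choose coordinates $((\zeta_i)_{i\in I},v)$ centered at $q$, and a frame of $L$, in which $f_1\cdots f_k=\prod\zeta_i$. We can arrange that $f=1$ if $f(q)\ne0$, and $f=v_1$ if $q\in H_1$. Let $e^{-\gamma}$ be the squared norm of the resulting frame of $K_M\otimes L$, so $\omega_M=\ddb\gamma$. With $|dv|^2=\prod i\,dv_a\wedge d\bar v_a$, the volume forms
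\[ \Omega_t=e^\gamma\Big|\operatorname{Res}\frac{d\zeta\wedge dv}{\prod\zeta_i-tf}\Big|^2\ \text{ on }X_t,\qquad\Omega_I=e^\gamma|dv|^2\ \text{ on }D_I^\circ \]
are globally defined. If $f=1$ or $f=v_1$, the residue is $\pm\bigwedge_{i\ne i_0}d\log\zeta_i\wedge dv$ for any $i_0\in I$. The K\"ahler-Einstein metric is
\[ \omega_t=\omega_M+\ddb\varphi_t,\qquad\omega_t^n/n!=e^{\varphi_t}\Omega_t. \]

Cheng and Yau \cite{CY} solve $(\omega+\ddb u)^{\dim}=e^{u+G}\omega^{\dim}$ on a complete K\"ahler manifold of bounded geometry, for $G$ bounded with all derivatives. The solution is unique among bounded ones, and the new metric is equivalent to $\omega$. On $D_I^\circ$ this gives $\omega_I=\omega_M+\ddb\varphi_I$ with volume form $e^{\varphi_I}\Omega_I$. It is equivalent to $\omega_M-2\sum_{l\notin I}\ddb\log\ell_l$, and $\varphi_I+2\sum_{l\notin I}\log\ell_l$ is bounded \cite{Kob,TY}. On the tube over $\Delta_J$, starting from the potential $-2\sum\log b_i$, it gives $F_J$ (see also \cite{Zhang}). This function is symmetric, $F_J+2\sum\log b_i$ is bounded, and $D^2F_J$ is equivalent to $\sum db_i^2/b_i^2$. The determinant is taken in all but one of the $b_i$, and $F_J=0$ if $|J|=1$.

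The possible limits $(q,a)$ form the compact set $\mathcal K=\bigcup_JD_J\times\overline\Delta_J$. We define a function on $X_t$ and a bounded function on $\mathcal K$ by
\begin{align*}
\psi_t&=2\log T-2\sum_{i=1}^k\log\ell_i',\\
u(q,a)&=\varphi_I(q)+2\sum_{l\notin I}\log\ell_l(q)+F_J(a)+2\sum_{i\in J}\log a_i+|I\setminus J|\log2.
\end{align*}
Without the truncation, $\psi_t$ is the background potential used in \cite{Ruan,Zhang}. The goal of this section is the following.

\begin{theorem}\label{potential}
If $p_j\to(q,a)$, then $(\varphi_{t_j}-\psi_{t_j})(p_j)\to u(q,a)$.
\end{theorem}

\subsection{A uniform bound}
\begin{lemma}\label{C0}
For small $t$ we have $|\varphi_t-\psi_t|\le C$.
\end{lemma}
\begin{proof}
Cover $X_0$ by finitely many charts as above. If $\beta$ is a diagonal $(1,1)$-form with coefficients $\beta_a>0$, then $\beta^n/\Omega_t$ on $X_t$ is comparable to
\begin{equation}\label{vol}
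\Big(\prod_a\beta_a\Big)\sum_a\beta_a^{-1}\Big|\partial_a\Big(\prod\zeta_i-tf\Big)\Big|^2.
\end{equation}

\emph{Upper bound.} The value $\psi_t$ is the minimum of $2\log T-2\sum\log x_i$ over $0<x_i\le\ell_i$ with $\sum x_i=T$. Let $\varphi_t-\psi_t$ be maximal at $p$, let $h$ be the level at $p$, and pick $i_0$ with $\ell_{i_0}(p)>h$. Near $p$ put $x_i=\ell_i$ if $\ell_i(p)\le h$, put $x_i=h$ for the other $i\ne i_0$, and put $x_{i_0}=T-\sum_{i\ne i_0}x_i$. This gives a smooth function touching $\psi_t$ from above at $p$. Its complex Hessian shows that $\omega_t\le C\beta$ at $p$, where $\beta$ has coefficient $e^{\ell_i'}\ell_i'^{-2}$ in the direction $\zeta_i$ and $1$ in the directions $v$.

Since $\sum_I\ell_i'=T+O(1)$, the product in Equation \ref{vol} is at most $Ce^TT^{-2}e^{\psi_t}$. The squared derivative is at most $Ce^{\ell_i'-T}$ in the direction $\zeta_i$ and $Ce^{-T}$ in the directions $v$, so the sum is at most $Ce^{-T}T^2$. Hence $e^{\varphi_t}\le Ce^{\psi_t}$ at $p$.

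\emph{Lower bound.} We use the potential of a hyperbolic cone, as in \cite{Gue}:
\[ \mathsf g(\ell)=-2\log\big(T(1-e^{-\ell/T})\big),\qquad\underline\psi_t=2\log T+\sum\mathsf g(\ell_i). \]
Then $\underline\psi_t-\psi_t$ is bounded, $|\mathsf g'|\le2/\ell$, and $\mathsf g''=2e^{-\ell/T}e^{\mathsf g}\le2/\ell^2$. So off $\{f=0\}$, the form $\underline\omega=\omega_M+\ddb\underline\psi_t$ dominates both $\frac12\omega_M$ and $c\beta$, where now $\beta_i=\mathsf g''(\ell_i)/|\zeta_i|^2$. We claim that
\begin{equation}\label{subsol}
\underline\omega^n\ge ce^{\psi_t}\Omega_t.
\end{equation}
If $|I|=1$ this holds because $\psi_t$ is bounded. If $f=v_1$, then Equation \ref{vol} equals
\[ \prod_I\mathsf g''(\ell_i)\Big(\sum_I\frac1{\mathsf g''(\ell_i)}+\frac1{|v_1|^2}\Big)\ge c|v_1|^{2/T}T^{-2}e^{\psi_t}\big(T^2+|v_1|^{-2}\big), \]
because some $\ell_i\ge T/k$. Now use Equation \ref{elem}. If $f=1$, the same computation applies without the terms in $v_1$.

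For small $\epsilon>0$, at a minimum of $\varphi_t-\underline\psi_t-\epsilon\log\|f\|^2$ we have $f\ne0$ and $\omega_t\ge\frac12\underline\omega$. So the minimum is at least $-C$. Let $\epsilon\to0$.
\end{proof}

\subsection{Convergence away from the singular points}\label{s:away}
Let $p_j\to(q,a)$; we often drop the index $j$ from $t$ and $T$. Fix $i_0\in J$, and put $T^{(i)}=T$ for $i\in J$ and $T^{(i)}=\ell_i(p_j)$ for $i\in I\setminus J$. The latter tend to infinity and are $o(T)$. Let $S=S_{I,J}$. Let $Z=\{f=0\}\subset S$ if $|I|\ge2$, and $Z=\emptyset$ if $|I|=1$. With $\mathrm{pr}$ a smooth retraction of a tubular neighborhood onto $D_I$, define a map from part of $X_t$ to $S$ by
\[ \Xi_j=\Big(\mathrm{pr},\ \big(\ell_i'/\textstyle\sum_J\ell_l'\big)_{i\in J},\ \big(\ell_i/T^{(i)}\big)_{i\in I\setminus J}\Big)\quad\text{if }|J|=1, \]
and by the same formula with $\ell$ in place of $\ell'$ if $|J|\geq2$.

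Over a compact subset of $S\setminus Z$, for large $j$, this is a torus bundle. On local universal covers we use the coordinates $v$ and $\log\zeta_i/T^{(i)}$, $i\in I\setminus\{i_0\}$. In them the $\zeta_i$ tend to zero with all derivatives, and $\Xi_j$ converges smoothly to the map given by $v$ and $b_i=-2\operatorname{Re}(\log\zeta_i/T^{(i)})$. Set
\[ \Psi=\varphi_I+F_J+\sum_{I\setminus J}\log\frac2{b_i^2},\qquad\mathsf c_j=2\sum_{I\setminus\{i_0\}}\log T^{(i)},\qquad\Psi_j=\Psi\circ\Xi_j-\mathsf c_j. \]
Then $\omega_M+\ddb\Psi_j$ converges smoothly on these covers to $\omega_S=\ddb(\gamma+\Psi)$. This is a product of K\"ahler-Einstein metrics, and its quotient by the imaginary translations is $g_{I,J}$. From the definitions, over compact sets,
\begin{equation}\label{approx}
(\omega_M+\ddb\Psi_j)^n/n!=e^{\Psi_j+o(1)}\Omega_t,\qquad\Psi_j-\psi_t=u\circ\Xi_j+o(1).
\end{equation}

\begin{lemma}\label{away}
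Over compact subsets of $S\setminus Z$, we have $\varphi_t-\Psi_j\to0$ uniformly and $\omega_t\to\omega_S$ smoothly on local universal covers. In particular Theorem \ref{potential} holds if $q\notin H_1$.
\end{lemma}
\begin{proof}
Consider
\[ \Theta=\sum_{l\notin I}\log\ell_l-\sum_J\log b_i+\sum_{I\setminus J}\log(b_i+b_i^{-1})-\log\|f\|^2, \]
omitting the last term if $|I|=1$. It is nonnegative and proper on $S\setminus Z$, and $|\ddb\Theta|_{\omega_S}\le C$. By Lemma \ref{C0} and Equation \ref{approx}, $|\varphi_t-\Psi_j|\le C+o(1)$ with $C$ independent of the compact set. So for $\epsilon>0$, over any sufficiently large sublevel set of $\Theta$, the function $\varphi_t-\Psi_j-\epsilon\Theta\circ\Xi_j$ has an interior maximum for large $j$. There $\omega_t\le(1+C\epsilon)(\omega_M+\ddb\Psi_j)$, so $\varphi_t-\Psi_j\le C\epsilon+o(1)$. Therefore $\varphi_t-\Psi_j\le\epsilon(C+\Theta\circ\Xi_j)+o(1)$ on the whole set. The lower bound is symmetric. Let $\epsilon\to0$ and apply Lemma \ref{savin}.
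\end{proof}

\subsection{Convergence near the singular points}\label{s:near}
Now let $q\in H_1$, so that $X_t=\{\prod_I\zeta_i=tv_1\}$. We parameterize it by coordinates $((z_i)_{i\in J},w)$ of rank $|J|-1$:
\begin{gather*}
v_1=\frac yT,\qquad v_a=v_a(p_j)+\frac{w_a}T\ \ (a\ge2),\\
\zeta_l=\zeta_l(p_j)e^{T^{(l)}w^l/T}\ \ (l\in I\setminus J),\qquad\zeta_i=z_i\Big(\frac t{T\prod_{I\setminus J}\zeta_l}\Big)^{1/|J|}\ \ (i\in J).
\end{gather*}
Here $w$ consists of the $w_a$ and the $w^l$. The function $\phi_j=T^2(\gamma+\varphi_t+\mathsf c_j)$ is a potential of $T^2\omega_t$, and the formula for the residue gives $\MA(\phi_j)=e^{\phi_j/T^2}$.

For $i\in J$ we have $\ell_i=T/|J|-\xi_i+o(T)$, and so $\ell_i'/T=1/|J|-\Pi_i(\xi)/T+o(1)$. In particular $\varpi(p_j)/T\to\se^*=(x^*,0,0)$ with $x_i^*=1/|J|-a_i$. To a point $\se=(x,y,w)$ near $\se^*$ we associate the point of $S$ with
\[ v=(y,w_2,\dots),\qquad b_i=1/|J|-x_i\ \ (i\in J),\qquad b_l=1-2\operatorname{Re}w^l\ \ (l\in I\setminus J). \]
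In this way $u$ and $U=\gamma+\Psi$ become functions of $\se$. The function $U$ is strictly psh, $\sD(U)=e^U$, and $U$ has the symmetry of $F_J$. Substituting the definitions, we find that where $\varpi/T$ is near $\se^*$,
\begin{equation}\label{dictionary}
T^{-2}\phi_j-U(\varpi/T)=\varphi_t-\psi_t-u(\varpi/T)+o(1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{potential}]
As in \cite{BP}, let $\overline u(q,a)$ and $\underline u(q,a)$ be the largest and smallest limits of $\varphi_t-\psi_t$ along sequences converging to $(q,a)$. They are finite by Lemma \ref{C0}, and upper and lower semicontinuous respectively. Both equal $u$ when $q\notin H_1$.

For $q\in H_1$ make the change of coordinates of Section \ref{s:rank} with $r_j=T$, and let $\phi_j'=\phi_j\circ G_j-T^2A(\cdot/T)$. By Equations \ref{L}, \ref{taylor} and \ref{dictionary}, on $B'_{\delta T}$ with $\delta$ small,
\[ T^{-2}\phi_j'=U'(\varpi'/T)+(\varphi_t-\psi_t-u)+o(1),\qquad c|\se|^2\le U'(\se)\le C|\se|^2. \]
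For each $\sigma>0$ the term in parentheses tends to zero uniformly on $\{|y|=\sigma\delta T\}$.

The point $p_j'$ lies in a polydisc $\{|z_i'|\le\mathrm{const},\ w'=0\}$ whose distinguished boundary has $|y|=\sigma\delta T$ and the same value of $\Pi$ as $p_j'$. Since $\phi_j'$ is psh, $T^{-2}\phi_j'(p_j')\le C\sigma^2+o(1)$. Hence $\overline u\le u$. On the other hand, $u$ is continuous on each $D_I^\circ\times\Delta_J$, where the points with $q\notin H_1$ are dense. So $\overline u=u$, and $u-\underline u$ is upper semicontinuous on $\mathcal K$.

Suppose that its maximum $\beta$ is positive. It is attained at some $(q,a)$ with $q\in H_1$. Choose $p_j$ realizing $\underline u(q,a)$, so that $T^{-2}\phi_j'(p_j')\to-\beta$. On the boundary of $B'_{\delta T}\cap\{|y|<\sigma\delta T\}$ we have
\[ T^{-2}\phi_j'\ge\min(0,c\delta^2-\beta)-o(1). \]
Since $\MA(\phi_j')$ is bounded, we can compare $\phi_j'$ with a fixed multiple of the function $\chi$ of Equation \ref{chi}. At $p_j'$ this gives $-\beta\ge\min(0,c\delta^2-\beta)-C\sigma^{2/n}$, which is false for small $\sigma$.
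\end{proof}

Theorem \ref{potential} and Equation \ref{dictionary} verify the hypotheses of Lemma \ref{rank}. We record the conclusion.

\begin{proposition}\label{start}
If $p_j\to(q,a)$ with $q\in H_1$, then potentials of $T_j^2\omega_{t_j}$ around $p_j$ form a flat sequence with $R_j=\delta_jT_j$, for any $\delta_j$ tending to zero slowly enough. Its rank $m(a)$ is one less than the number of maximal coordinates of $a$. If $m(a)\ge1$, then $\kappa=\kappa_J(a)$.\qed
\end{proposition}

\section{Limiting Behavior of the Metrics}\label{s:proofs}

\subsection{Gromov-Hausdorff convergence}
\begin{lemma}\label{GH}
Let $Y$ be a pointed measured Gromov-Hausdorff limit of complete manifolds of fixed dimension with a uniform lower Ricci bound. Let $S$ be a complete connected Riemannian manifold, and $Z\subset S$ a closed submanifold of codimension two. Suppose $\iota:S\setminus Z\to Y$ is a locally isometric open embedding that takes null sets to null sets. Then $\iota$ extends to an isometry from $S$ onto $Y$.
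\end{lemma}
\begin{proof}
Since $Z$ has codimension two, $\iota$ is $1$-Lipschitz for $d_S$. For the same reason, the unit vectors whose geodesics meet $Z$ form a null set in the unit tangent bundle. So for almost every $s$, almost every geodesic from $s$ misses $Z$. Fix such an $s$.

A minimizing geodesic from $\iota(s)$ is the image of a geodesic of $S$ for as long as the latter misses $Z$. Let $N$ be the set of points of $Y$ to which every minimizing geodesic from $\iota(s)$ leaves the image of $\iota$. Near $\iota(s)$ these geodesics fill a null set. By the measure contraction property \cite{Sturm}, contracting a ball along minimizing geodesics toward a point, by any positive factor, leaves a set of positive measure. So $N$ contains no ball. Each point outside $N$ is some $\iota(s')$ with $d(\iota(s),\iota(s'))\ge d_S(s,s')$. By continuity $\iota$ preserves distances, and its image is dense.
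\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{curv}}
\begin{proof}[Proof of Theorem \ref{main}]
(1) Take base points over some $s'\in S\setminus Z$. By Lemma \ref{away}, any measured limit contains a copy of $S\setminus Z$ as in Lemma \ref{GH}, so it is $S$. Let $s=(q,a,1,\dots,1)$. If $q\notin H_1$ we can take $s'=s$. Otherwise, by Proposition \ref{start} and Lemma \ref{dist}, $p_j$ is at distance $O(\delta_j)$ from a point with $|v_1|=\delta_j/8$ whose image in $S$ tends to $s$. If $\delta_j\to0$ slowly, Lemma \ref{away} holds on a region that contains this point. So the distance from $p_j$ to the fiber over $s'$ is at most $Cd_S(s,s')+o(1)$. Let $s'\to s$.

(2) All logarithmic and flat coordinates used above are affine functions of $v$ and the $\log\zeta_i$, $i\ne i_0$, if we take $i_0$ in the last index set. So they are defined on $X_t$ modulo discrete groups of translations, and these fix $y$. Quotients of Euclidean space by such groups subconverge to a product $S'$ of a Euclidean space and a flat torus. If $q\notin H_1$, the claim now follows from Lemma \ref{away}.

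If $q\in H_1$, put $s_j=T_j/\Lambda_j$ and run the descent from Proposition \ref{start}. Stop as soon as a centered sequence has $\rho(p_j)=O(s_j)$. Until then we can choose every radius much larger than $s_j$. If Case 1 or 2 occurs first, the rescaled metrics converge smoothly in the coordinates, and we conclude as before. Otherwise Lemma \ref{good}(1) gives smooth convergence at scale $s_j$ off $\{y=0\}$. Lemma \ref{GH} identifies the limit with $S'$, and by Lemma \ref{dist} the points $p_j$ stay at bounded distance.

(3) If $q\notin H_1$, the limit is flat by Lemma \ref{away}; there is no collapsing because $T^{(i)}\le T$. Also $d(p_j,H_1)$ is bounded below. If $q\in H_1$, Propositions \ref{start} and \ref{limit} give local biholomorphisms from an exhaustion of $\C^n$ to $X_{t_j}$, under which $T_j^2g_{t_j}$ converges smoothly to a complete model. The periods of the logarithmic coordinates are at least $2\pi$, so these maps are injective on a ball of fixed size. Hence a smooth pointed limit exists, and the maps subconverge to a Riemannian covering of it.

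On $X_t$, the set $H_l$ is where at least $l+1$ of the $f_i$ vanish. In Cases 1 and 2 the preimage of $H_1$ is empty. In Case 3 with last rank $m'$, the preimage of $H_{m'}$ contains the origin and that of $H_{m'+1}$ is empty. Since the model is complete, $m'=m$. Taking $M=\C P^{m+2}$, $k=m+1$ and $p_j\in H_m$ shows in particular that $\Phi_m$ exists for every $m$.

If $H_2=\emptyset$ and $m=1$, then $|I|=|J|=2$ and $a=(\frac12,\frac12)$. No logarithmic coordinates are introduced, so the maps are injective. Here $F_J=\log(2\pi^2/\sin^2\pi b_1)$ and $\kappa=\pi^2/2$. By Section \ref{s:lebrun}, the circles have length $2\pi\sqrt{8\kappa}=4\pi^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{curv}]
It suffices to prove the bound along a subsequence of any sequence $p_j\to(q,a)$. If $q\notin H_1$, use Lemma \ref{away}. Whenever Lemma \ref{rank} produces rank $0$, Lemma \ref{savin} on $B'_{\delta r_j}$ shows that the curvature at $p_j$ is $O(r_j^{-2})$. With $r_j=T$ this settles the case $m(a)=0$. Otherwise consider the last centered sequence of positive rank in the descent. In each of Cases 2--4 the curvature of $T^2g_t$ at $p_j$ is $O((1+\rho(p_j))^{-2})$. The origin maps to $H_1$, so $T\,d(p_j,H_1)\le C(1+\rho(p_j))$ by Lemma \ref{dist}. This proves the bound.

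Let $\mathsf c$ be the supremum of $c_{m(a)}/\kappa_J(a)$ over all $J$ such that $f$ vanishes somewhere on $D_J$ and all $a\in\Delta_J$ with $m(a)\ge1$. It is positive and depends only on the largest such $|J|$. By Theorem \ref{main}(3) and the monotonicity of $c_m$, $\limsup T^{-2}\max|\Rm|\le\mathsf c$. Conversely, given $J$ and $a$, choose $q\in D_J^\circ\cap H_1$. Let $p_t$ have $v=0$, $\zeta_i=0$ when $a_i$ is maximal, and $\zeta_i=|t|^{a_i}$ otherwise. Then $p_t\in H_{m(a)}$ and $p_t\to(q,a)$. So $\liminf T^{-2}\max|\Rm|\ge\mathsf c$, and $\mathsf c$ is finite by the bound just proved.

If $H_2=\emptyset$, Section \ref{s:lebrun} with $l=2\pi$ gives $\mathsf c=2\sqrt6/\pi^2$, and $T^2=4(\log|t|)^2$.
\end{proof}

\subsection{Proof of Theorem \ref{neck}}\label{s:neck}
Let $\ell_i=-\log\|\zeta_i\|^2$. The Calabi model metric on $L_i$ is $\omega_D+\ddb\mathsf F_i(\ell_i)$, where $\mathsf F_i$ is a decreasing solution, for large $\ell$, of
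\[ \int_0^{\mathsf F_i'}(1+k_i\tau)^{n-1}\tau\,d\tau=e^{\mathsf F_i},\qquad \mathsf F_i'\to0. \]
Thus $(1+k_i\mathsf F_i')^{n-1}\mathsf F_i''=e^{\mathsf F_i}$, which is the Einstein equation, and $\mathsf F_i=-2\log\ell+O(1)$.

\begin{proof}
Let $M=\{\ell_1,\ell_2\ge\ell_*\}\subset L_1\oplus L_2$ and $f_i=\zeta_i$, and scale $f$ so that $\|f\|<1$. The bundle $K_M\otimes L$ is the pullback of $K_D$. Put $\varsigma=\|\zeta_1\|^2+\|\zeta_2\|^2$. For large $\ell_*$ we may take $\omega_M=\omega_D+\ddb\varsigma$, and then $\Omega_t=e^\varsigma\omega_D^{n-1}\wedge i\partial\ell_i\wedge\bar\partial\ell_i/(n-1)!$ for either $i$. We solve the equation for $\varphi_t$ with boundary values $\mathsf F_i(\ell_*)-\varsigma$ on $\{\ell_i=\ell_*\}$. By Guan and Li \cite[Theorem 1.1]{GL}, on a compact manifold with smooth boundary this problem has a smooth solution provided it has a smooth subsolution with positive associated form and the same boundary values.

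The functions $\mathsf F_i(\ell_i-1)-\mathsf F_i(\ell_*-1)+\mathsf F_i(\ell_*)-\varsigma$ are strict subsolutions, have the right values on $\{\ell_i=\ell_*\}$, and tend to $-\infty$ with $-\ell_i$. By Equation \ref{subsol}, $\underline\psi_t-C$ is a continuous strict subsolution. Richberg's smoothing \cite{Rich} uses local convolutions and regularized maxima, so by the concavity of $\det^{1/n}$ it approximates $\underline\psi_t-C$ uniformly by smooth strict subsolutions. For large $C$ and small $t$, a regularized maximum of the three functions is the required subsolution. By the maximum principle the solution is unique, hence circle-invariant.

The arguments of Section \ref{s:global} now apply, with the Calabi potentials $\mathsf F_i-\varsigma$ as the functions $\varphi_I$, $|I|=1$. The only change is that an extremum may lie on the boundary. There $\varphi_t-\psi_t$ is bounded, as Lemma \ref{C0} requires, and $\varphi_t-\Psi_j\to0$, as Lemma \ref{away} requires. Lemma \ref{away} with $|I|=1$ is the convergence to the Calabi models. Their cusps are complete, so if $q\in D$ the distance from $p_j$ to the boundary tends to infinity. The proof of Theorem \ref{main} therefore goes through unchanged.
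\end{proof}

\end{document}
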